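\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{notation}[para]{Notation}
\newtheorem{definitions}[para]{Definitions}
\newtheorem{defrem}[para]{Definition and Remarks}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem*{PropA}{Proposition A}
\newtheorem*{PropB}{Proposition B}
\newtheorem*{ThmC}{Theorem C}
\numberwithin{equation}{para}
\newcommand\RR{\mathbb R}
\newcommand\nc[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[A free $2$-sphere that is wild]{Actualizing subgroups in metrically small submanifolds: a free $2$-sphere that is wild}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $2$-sphere $S\subset\RR^3$ is called free if, for every $\varepsilon>0$, it can be mapped into each of its complementary domains by a map moving no point more than $\varepsilon$. The free surface problem asks whether every free $2$-sphere is tame. We show that the answer is no.

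The proof uses towers of coverings. A finitely generated subgroup that lifts far up a suitable tower can be placed in a small submanifold, at the cost of one storey of the tower. Repeating this lets us carry a loop a long distance, by a controlled homotopy, through the complement of a system of small handles.
\end{abstract}

\maketitle

\section{Introduction}

Bing \cite{B1} proved that a $2$-sphere $S\subset\RR^3$ is tame if its inclusion map can be approximated by embeddings into each complementary domain. (Here \emph{tame} means that some homeomorphism of $\RR^3$ takes $S$ to a polyhedron.) Hempel \cite{H1} obtained the same conclusion when $S$ can be deformed instantly into each complementary domain. Both hypotheses imply that $S$ is \emph{free}: for each component $U$ of $\RR^3-S$ and each $\varepsilon>0$, there is a continuous map $S\to U$ moving no point more than $\varepsilon$.

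The \emph{free surface problem} asks whether freeness alone implies tameness. Gillman \cite{Gi} recorded it in 1969 as the basic unsolved problem about these spheres. Partial results are in \cite{Mc}, \cite{H2} and \cite{Gi}; see also the surveys \cite{BC} and \cite{Bu}. As far as we know the problem has remained open. The natural attack is to desingularize the maps by a tower argument \cite{Pa}, \cite{SW}, but this gives no metric control over the resulting sphere.

Guzman and Shalen \cite{GS} showed that a different kind of control does survive a tower. They lift a subgroup of a $3$-manifold group to the top of a tower and then pass through the storeys one at a time. At each storey they actualize the subgroup in a submanifold whose homology is bounded independently of the height. Our counterexample also uses a tower, and controls diameter in place of homology. Our coverings are infinite regular ones rather than the two-sheeted ones of \cite{GS}.

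If $F$ is a subset of a group $\Gamma$, set $S_0(F;\Gamma)=\Gamma$, and let $S_{r+1}(F;\Gamma)$ be the normal closure of $F$ in $S_r(F;\Gamma)$. These are the groups of our tower (see \ref{tower}). We work in the manifold $M$ obtained from the box $[0,2]\times[0,1]\times[0,1]$ by attaching a $1$-handle to the face $x=0$. The coordinate $x$ is extended by $0$ over the handle, and $\Phi$ denotes the floor of the box. A \emph{tangle} is a finite system $\Theta$ of disjoint arcs with endpoints on $\Phi$. For an interval $J$, we write $G_J$ for the fundamental group of $x^{-1}(J)-\Theta$. The basic step is the following, which is proved in a more precise form as Proposition \ref{actualize}.

\begin{PropA}
Let $J\subset I$ be intervals, and let $F$ be a finite set of meridians of $\Theta$ lying in $x^{-1}(J)$. Let $A$ be a finitely generated subgroup of $S_{r+1}(F;G_I)$. Then, after an isotopy which is supported in $x^{-1}(I)$ and moves only the arcs having a meridian in $F$, the group $A$ lies in the image of $S_r(F;G_J)$.
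\end{PropA}

An \emph{Alexander move} replaces an arc by two clasped arcs, as in the horned sphere \cite{Al}. Let $\alpha_0$ be the standard arc that runs once over the handle of $M$. The next result is proved as Proposition \ref{block}.

\begin{PropB}
For every $\delta>0$ there exist a tangle $\Theta$, obtained from $\alpha_0$ by Alexander moves and isotopies, and a map $f:\Phi\to M$, such that
\begin{itemize}
\item $x$ varies by less than $\delta$ on each arc of $\Theta$;
\item $f$ is the identity on $\partial\Phi$, and $|x\circ f-x|<\delta$; and
\item every arc of $\Theta$ that meets $f(\Phi)$ lies in $\{x>1/2\}$.
\end{itemize}
\end{PropB}

Alexander moves never kill a loop in the complement. Proposition B therefore allows a surface to be mapped off a handle with small motion, provided that we cut some other handles far away. Iterating this gives the main result, proved as Theorem \ref{main}.

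\begin{ThmC}
There is a free $2$-sphere in $\RR^3$ which is not tame. It can be chosen to bound a $3$-cell.
\end{ThmC}

Thus neither the injectivity in Bing's theorem nor the homotopy in Hempel's theorem can be dispensed with.

We sketch the proof of Proposition B. Let $\omega$ be the boundary of the face $x=0$. We must carry $\omega$ to $x=1$ by a succession of homotopies, each confined to a short interval. By Proposition A, a loop in $S_K$ can be advanced one step at the cost of one storey. The arcs moved in that step must not be moved again, or they would become long. So we pass their role on to fresh arcs, using a relay which costs no storeys (Lemma \ref{relay}). A loop in $S_K$ can then be advanced $K$ steps.

The difficulty is that each isotopy drags the earlier homotopies along, so that they acquire long feelers. Algebraically, the feelers are conjugates of loops that die only at the far end. To shorten them we carry the conjugating loops along too. This is possible because, when all the arcs are very short, the loops in question lie high in the tower defined by all the meridians (Lemma \ref{deep}). The second transport has a much coarser step than the first, and it creates feelers of its own. However, it can stop a distance $1/n$ before the first one does. After $n$ rounds no long feelers remain.

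The relay combines two classical ideas: the chain of eyebolts in Bing's hooked rug \cite{B2}, and Whitehead's nested solid tori, each null-homotopic in the one before \cite{Wh}. The isotopies are ordinary finger moves.

Section \ref{prelim} fixes conventions, and Section \ref{towers} treats the towers. Section \ref{act} contains Proposition A and the transport lemma. Proposition B is proved in Section \ref{ladders}, and Theorem C in Section \ref{final}.

\section{Preliminaries}\label{prelim}

Until Section \ref{final}, everything is piecewise linear. The normal closure of a set $C$ is written $\nc C$.

\begin{definitions}
Let $Y$ be a connected $3$-manifold and let $\Phi\subset\partial Y$ be a surface. A \emph{tangle} is a finite union of disjoint properly embedded arcs whose endpoints, called \emph{feet}, lie in $\inter\Phi$.

Let $T\cong D^2\times[0,1]$ be a thin tube about an arc $\alpha$ of a tangle, with its end disks in $\Phi$. An \emph{Alexander move} replaces $\alpha$ by two arcs in $T$ forming a standard clasp. One of them has both feet in $D^2\times\{0\}$, and the other has both feet in $D^2\times\{1\}$. The clasp may be placed anywhere along $\alpha$.

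A \emph{refinement} of a tangle is the result of finitely many Alexander moves and ambient isotopies fixed on $\partial Y-\inter\Phi$.
\end{definitions}

\begin{lemma}\label{inject}
Suppose that all meridians of $\Theta$ have infinite order in $\pi_1(Y-\Theta)$, and that $\Theta'$ is obtained by an Alexander move in a tube $T$. Then all meridians of $\Theta'$ have infinite order in $\pi_1(Y-\Theta')$. A closed curve in $Y-(\Theta\cup T)$ which is essential in $Y-\Theta$ is essential in $Y-\Theta'$.
\end{lemma}

\begin{proof}
The group $\pi_1(T-\Theta')$ is free on meridians of the two new arcs, and the core of $\partial D^2\times[0,1]$ represents their commutator \cite[Example 2B.2]{Ha}. By van Kampen's theorem, $\pi_1(Y-\Theta')$ is the free product of $\pi_1(Y-\Theta)$ and this free group, amalgamated over an infinite cyclic group. Both factors inject.
\end{proof}

\begin{notation}\label{model}
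Let $X=[0,2]\times[0,1]\times[0,1]$, with coordinates $(x,y,z)$. Its \emph{floor} $\Phi$ is the face $z=0$, its \emph{wall} $\Lambda$ is the face $y=0$, and its \emph{base edge} is $\Phi\cap\Lambda$. Let $M=X\cup H_0$, where $H_0$ is an orientable $1$-handle attached to the interior of the face $x=0$. Set $x=0$ on $H_0$.

A set or map lies \emph{over} an interval $J$ if it, or its image, is contained in $x^{-1}(J)$. Such intervals are always open. The \emph{width} of a set is the diameter of its image under $x$. Tangles in $M$ are taken to be vertical near the floor.

Let $\alpha_0$ be the core of $H_0$, continued to the floor by two short unknotted arcs in $X$. By an isotopy its width can be made as small as we please.

Define $H_{r+1}\subset H_r$ by replacing each handle of $H_r$ by two thinner clasped handles, and set $M_r=X\cup H_r$. The cores of the handles of $H_k$, continued to the floor close to $\alpha_0$, form a refinement of $\alpha_0$ lying in $M_k$. Each handle of $H_{r+1}$ enters and leaves a handle of $H_r$ through the same end. Hence:
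\begin{equation}\label{null}
\text{every closed curve in $M_{r+1}$ over $J$ is null-homotopic in $M_r$ over $J$.}
\end{equation}
\end{notation}

\begin{defrem}
Let $\Theta$ be a tangle in $M_k$. A \emph{loop} is a path in $M_k-\Theta$ with endpoints in $\Lambda$. Homotopies of loops avoid $\Theta$ and keep the endpoints in $\Lambda$; we regard them as singular disks. The loops over $J$, up to homotopy over $J$, form a group
$$G_J=\pi_1\big((M_k-\Theta)\cap x^{-1}(J),\ \Lambda\cap x^{-1}(J)\big),$$
in which a contractible part of the wall serves as base point. The index $k$ and the tangle will be clear from the context. We use the same symbol for a loop and its class.

A \emph{meridian} of an arc is a loop that runs along a \emph{tail} to a small circle about the arc, goes round the circle, and returns along the tail. We let $\omega$ be the boundary of the face $x=0$, based at the origin and starting along the floor.

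Loops and homotopies may meet the floor. If $\Delta\subset\Phi$ is a disk, we can \emph{raise} them off $\Delta$ by the map $z\mapsto\max(z,\varepsilon b(x,y))$. Here $\varepsilon$ is small, and $b:\Phi\to[0,1]$ equals $1$ on $\Delta$ and is supported near $\Delta$. Raising preserves $x$, the wall, the complement of $\Theta$ and all homotopy classes. We do not distinguish a loop from its raised version.
\end{defrem}

\section{Towers of subgroups}\label{towers}

\begin{defrem}\label{tower}
For a subset $F$ of a group $\Gamma$, set $S_0(F;\Gamma)=\Gamma$, and let $S_{r+1}(F;\Gamma)$ be the normal closure of $F$ in $S_r(F;\Gamma)$. These subgroups decrease with $r$ and increase with $F$ and $\Gamma$. Clearly
\begin{equation}\label{shift}
S_{r+1}(F;\Gamma)=S_r(F;S_1(F;\Gamma)).
\end{equation}

Suppose that $\Gamma=\pi_1(Y-\Theta)$ and that $F$ consists of one meridian of each arc. Then $S_1(F;\Gamma)$ is the group of the complement of the preimage of $\Theta$ in the universal covering of $Y$. The set $F$ singles out one lift of each arc. Removing the other lifts from the covering and repeating the construction gives $S_2(F;\Gamma)$, and so on. Thus the $S_r$ are the groups of a tower in which one passes alternately to a covering and to a submanifold.
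\end{defrem}

\begin{lemma}\label{algebra}
\begin{enumerate}[(a)]
\item An element of $\Gamma$ lies in $S_r(F;\Gamma)$ if and only if, for some finite $A\subset\Gamma$, it is the value of a word in $S_r(F;\Psi)$, where $\Psi$ is the free group on $F\sqcup A$. The set $A$ may be taken from any given generating set of $\Gamma$.
\item If $F\subset S_K(F';\Gamma)$, then $S_r(F;\Gamma)\subset S_r(F';\Gamma)$ for all $r\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $r$, the formation of $S_r$ commutes with surjective homomorphisms and with directed unions of subgroups containing $F$. This gives (a).

For (b), assume the inclusion for some $r<K$. The group $S_{r+1}(F';\Gamma)$ contains $F$. It is normalized by $S_r(F';\Gamma)$, and hence by $S_r(F;\Gamma)$. It therefore contains $S_{r+1}(F;\Gamma)$.
\end{proof}

By (a), a statement $g\in S_r(F;G_J)$ has a finite \emph{witness}. This consists of finitely many loops over $J$, and one homotopy over $J$ from $g$ to a suitable word in these loops.

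The next two lemmas supply loops that lie high in a tower. In the first, $x$ may be measured in any unit.

\begin{lemma}\label{deep}
Let $1\le K\le k$, and let $\Theta$ be a tangle in $M_k$. Suppose that each arc $\alpha$ has a meridian $y_\alpha$ such that $\alpha\cup y_\alpha$ has width less than $1/K$. Let $Y$ be the set of those $y_\alpha$ that lie over $(a-1,b+1)$. Then every loop in $M_k$ over $(a,b)$ lies in $S_K(Y;G_{(a-1,b+1)})$, where the group is computed in $M_{k-K}$.
\end{lemma}

\begin{proof}
For $0\le r\le K$ set $J_r=(a-r/K,\,b+r/K)$. Let $P_r\le G_{(a-1,b+1)}$ be the subgroup represented by loops in $M_{k-r}$ over $J_r$. Thus $P_K$ is the whole group.

Let $r<K$. By \eqref{null}, a loop in $M_{k-r}$ over $J_r$ bounds a singular disk in $M_{k-r-1}$ over $J_r$, which we make transverse to $\Theta$. If the disk meets $\alpha$, then $\alpha\cup y_\alpha$ lies over $J_{r+1}$. So every element of $P_r$ is a product of $P_{r+1}$-conjugates of elements of $Y^{\pm1}$. Downward induction gives $P_r\subset S_{K-r}(Y;P_K)$.
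\end{proof}

A disk $\Delta\subset\Phi$ is \emph{admissible} if $\Delta\cap\partial\Phi$ is an arc in the interior of the base edge, no foot lies on $\partial\Delta$, and no arc has both feet in $\Delta$. A \emph{basis} of $\Delta$ is a set of meridians lying in $\Delta$, one about each foot in $\Delta$, which generates $\pi_1(\Delta-\Theta)$.

\begin{lemma}[Relay]\label{relay}
Let $\Delta$ be an admissible disk over $J$, and let $J'\subset J$ be an interval over which some subarc of $\Delta\cap\Lambda$ lies. Let $K\ge0$, and let finitely many loops and homotopies be given and raised off $\Delta$. Then there exist a refinement $\Theta'$ of $\Theta$ disjoint from them, and a disk $\Delta'\subset\Delta$ over $J'$ which is admissible for $\Theta'$ and has a basis $F'$, such that:
\begin{enumerate}[(a)]
\item only the arcs with a foot in $\Delta$ are changed, and each new arc lies arbitrarily close to the union of $\Delta$ with one of them;
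\item every arc of $\Theta'$ with a foot in $\Delta'$ lies over $J'$; and
\item each given loop that lay in $\Delta$ before raising belongs to $S_K(F';G_J)$, computed for $\Theta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an isotopy of embeddings $e_t:\Delta\to\Delta$, each taking $\Delta\cap\Lambda$ into itself, such that $e_0$ is the identity and $\Delta^*=e_1(\Delta)$ lies over $J'$. In a thin layer above $\Delta$, beneath the raised objects, replace the vertical end of each arc by the trace of its foot under $e_t$. This is an isotopy of the tangle. The trace of the isotopy carries every loop raised from $\Delta$, by a homotopy over $J$, to a loop in $\Delta^*$.

Perform an Alexander move on each of these arcs, placing the clasp very near its foot in $\Delta^*$. The arc is replaced by a long arc with both feet outside $\Delta$, and a short arc over $J'$ with both feet in $\Delta^*$. Starting with the short arcs, perform $K$ rounds of Alexander moves, each round acting on all the arcs produced by the previous one. All tubes are taken thin enough to miss the given objects and the homotopies just described. This defines $\Theta'$.

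Let $\Theta^*\subset\Theta'$ consist of the descendants of the short arcs. Choose an admissible disk $\Delta'\subset\Delta^*$ containing exactly one foot of each arc of $\Theta^*$, and let $F'$ be a basis of it. Then (a) and (b) hold.

Let $V_r$ be the union of a very thin layer above $\Delta^*$ with tubes about the arcs of round $r$, the short arcs being round $0$. We choose these so that $V_0\supset\dots\supset V_K$ and $V_0\cap\Theta'=\Theta^*\subset V_K$. As in \eqref{null}, each inclusion $V_{r+1}\to V_r$ is trivial on $\pi_1$.

Let $P_r$ be the image of $\pi_1(V_r-\Theta^*)$ in $G_J$. The kernel of $\pi_1(V_r-\Theta^*)\to\pi_1(V_r)$ is normally generated by $F'$. Hence $P_{r+1}\subset S_1(F';P_r)$, and so $P_K\subset S_K(F';G_J)$. Every loop in $\Delta^*-\Theta'$ represents an element of $P_K$, which gives (c).
\end{proof}

\section{Actualizing subgroups over short intervals}\label{act}

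\begin{proposition}\label{actualize}
Let $\Theta$ be a tangle in $M_k$, and let $J\subset I\subset W$ be intervals with $J$ meeting $(0,2)$. Let $\Gamma$ be the image of $G_I$ in $G_W$. Let $F$ be a finite set of meridians over $J$, and let $g_1,\dots,g_q$ be loops over $W$ with classes in $S_{r+1}(F;\Gamma)$. Let finitely many further loops and singular disks be given, with a finite graph containing the boundary marked in the domain of each disk.

Then there is a homeomorphism $h$ of $M_k$, supported in a disjoint union $\mathcal B$ of balls in $\inter M_k$ over $I$, such that:
\begin{enumerate}[(a)]
\item $\mathcal B$ misses $F$, the $g_t$ and the given loops, and meets only those arcs of $\Theta$ that have a meridian in $F$;
\item the preimage of $\mathcal B$ in each given disk is a disjoint union of subdisks missing the marked graph; and
\item for the tangle $h(\Theta)$, each $g_t$ is homotopic over $W$ to a loop over $J$ whose class lies in $S_r(F;G_J)$.
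\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{shift} and Lemma \ref{algebra}(a), there is a finite set $Z$ of $\Gamma$-conjugates of elements of $F$ such that $g_t=w_t(F,Z)$ in $G_W$ for each $t$. Here $w_t\in S_r(F;\Psi)$, where $\Psi$ is free on $F\sqcup Z$.

Each element of $Z$ is represented by a meridian over $I$ whose tail starts on the wall over $J$. Extend the tail by a radius of the small circle, so that it ends on the arc. By general position we may take these extended tails to be disjoint embedded arcs which lie in $\inter M_k$ except for their initial points. We may also assume that they miss all the loops mentioned in (a) and the images of the marked graphs, and that they cross the given disks transversely.

Delete a short initial segment from each extended tail, and let $\mathcal B$ be a thin regular neighborhood of what remains. Then (a) and (b) hold. Take the small circles to lie in $\inter\mathcal B$.

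Let $h$ be the finger move, supported in $\mathcal B$, which draws each small circle back along its tail, together with the piece of arc that it encircles. We continue until the whole meridian lies over $J$. Applying $h$ to the homotopies $g_t\simeq w_t(F,Z)$ gives $g_t\simeq w_t(F,h(Z))$ over $W$, in the complement of $h(\Theta)$. This is (c).
\end{proof}

From now on we write
$$I_i=(i-5,\,i+5),\qquad W_i=(i-15,\,i+5).$$
In the next lemma $x$ is measured in a unit small enough that the box has length greater than $N+5$.

\begin{lemma}[Transport]\label{transport}
Let $N\ge0$ and $K=N+1\le k$. Let $\Theta$ be a tangle in $M_k$ whose arcs have width less than $1/K$. For $0\le i\le N$, let $E_i$ be a finite set of loops over $(i-2,i+1)$, and let $R_i$ be a finite set of loops which are null-homotopic over $(i-2,i+1)$. Let finitely many further loops and homotopies be given. All of these lie in $M_k-\Theta$.

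Then there is a refinement $\Theta'$ of $\Theta$ in $M_{k-K}$, missing all the given loops, whose arcs have width less than $10$ and which has the following properties in $M_{k-K}-\Theta'$.
\begin{enumerate}[(a)]
\item There are finite sets $C_i$ of loops over $I_i$ for $0\le i\le N$, with $C_N=\emptyset$. For each $g\in E_j$ there are loops $g^{(i)}$ over $I_i$ for $j\le i\le N$. If we set $C_{-1}=\emptyset$ and $g^{(j-1)}=g$, then in $G_{W_i}/\nc{C_i}$ we have
$$C_{i-1}=1,\qquad R_i=1,\qquad g^{(i-1)}=g^{(i)}\quad(g\in E_j,\ j\le i).$$
\item Each given homotopy over an interval $(a,b)$ can be replaced by a homotopy between the same loops over $(a-10,\max(b,N+5))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the $E_i$ as disjoint sets, and compute all groups in $M_{k-K}$ for the current tangle. We keep a finite record of loops and singular disks. Initially it consists of the given objects and of null-homotopies of the elements of $R_i$ over $(i-2,i+1)$.

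\smallskip
\emph{Preparation.} After a small isotopy, the feet have distinct non-integral $x$-coordinates. Choose one foot of each arc $\alpha$. Let $y_\alpha$ be a meridian in the floor about this foot, with a tail on which $x$ is constant, so that $\alpha\cup y_\alpha$ has width less than $1/K$.

Set $J_i=(i+1,i+2)$. Let $Y_i$ be the set of those $y_\alpha$ that lie over $J_i$ if $i\ge1$, or over $(0,2)$ if $i=0$. Set $Y_i=\emptyset$ for $i<0$. For $0\le i\le N$, the set $Y_i$ lies in a comb-shaped admissible disk $Q_i$ over the same interval. We choose $Q_i$ to contain no other feet and to meet the base edge over $J_i$. By Lemma \ref{deep},
\begin{equation}\label{one}
E_i\subset S_K(Y_{i-4}\cup\dots\cup Y_i;\,G_{I_i}).
\end{equation}
Record witnesses for these inclusions.

We now perform stages $i=0,\dots,N$. Stage $i$ consists of an application of Lemma \ref{relay}, which only raises the recorded objects, followed by an application of Proposition \ref{actualize}. The latter gives a homeomorphism $h_i$ supported over $I_i$ and fixing the recorded loops. We apply $h_i$ to the tangle and to the recorded disks.

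If a point over $(a,b)$ is first moved by $h_j$, then $j+5>a$. After that it always has $x>j-5>a-10$. Therefore:
\begin{equation}\label{drift}
\parbox{0.8\textwidth}{a disk which lies over $(a,b)$ when it is recorded lies over $(a-10,\max(b,i+5))$ until the end of stage $i$.}
\end{equation}
This will give (b).

\smallskip
\emph{Stage $i$.} Set $\Delta_{-1}=F_{-1}=\emptyset$. For $i>0$, the previous stage provides an admissible disk $\Delta_{i-1}$ over $J_{i-1}$ with a basis $F_{i-1}$. For each $g\in E_j$ with $j<i$, it also provides a loop $g^{(i-1)}$ over $J_{i-1}$ and a recorded witness for
\begin{equation}\label{two}
g^{(i-1)}\in S_{K-i}(F_{i-1};G_{J_{i-1}}).
\end{equation}

Join $\Delta_{i-1}$ to $Q_i$ by a thin strip along the base edge; for $i=0$ just take $Q_0$. The result is an admissible disk over $(i,i+2)$ which is disjoint from the later combs. Apply Lemma \ref{relay} to it with $J'=J_i$. We obtain an admissible disk $\Delta_i$ over $J_i$, with a basis $F_i$, such that
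\begin{equation}\label{three}
F_{i-1}\cup Y_i\subset S_K(F_i;G_{(i,i+2)}).
\end{equation}
Record witnesses for this inclusion.

Let $\Gamma$ be the image of $G_{I_i}$ in $G_{W_i}$. Consider the witnesses for \eqref{one} and \eqref{two}, and those for \eqref{three} at the stages $j$ with $i-4\le j\le i$. They lay over $I_i$ when they were recorded. Their loops still lie over $I_i$, and by \eqref{drift} their disks lie over $W_i$. All these inclusions therefore hold with $\Gamma$ as the ambient group. By Lemma \ref{algebra}(b),
$$E_i\subset S_K(F_i;\Gamma),\qquad g^{(i-1)}\in S_{K-i}(F_i;\Gamma)\quad(g\in E_j,\ j\le i).$$

Since $K-i\ge1$, Proposition \ref{actualize} applies with the intervals $J_i\subset I_i\subset W_i$. It gives $h_i$, and loops $g^{(i)}\in S_{K-i-1}(F_i;G_{J_i})$ which are homotopic over $W_i$ to the $g^{(i-1)}$. Record witnesses, so that \eqref{two} holds at the next stage.

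By \eqref{drift}, the elements of $R_i$ are null-homotopic over $W_i$ at this point. Record null-homotopies over $W_i$ of these elements and of the loops $g^{(i-1)}(g^{(i)})^{-1}$. Call them the \emph{tagged disks} of stage $i$. This ends the stage.

\smallskip
\emph{Widths.} The map $h_i$ moves only the arcs with a foot in $\Delta_i$. These lie over $J_i$ beforehand, so they lie over $I_i$ afterwards. The next relay, if there is one, replaces them by arcs over $I_i$. Among these, only those with a foot in $\Delta_{i+1}$ are ever changed again.

Likewise, an original arc with a foot in $Q_i$ is replaced at stage $i$ by arcs over $I_i$, of which only those with a foot in $\Delta_i$ are changed again. So each arc of the final tangle $\Theta'$ either is an original arc or lies over some $I_i$.

\smallskip
\emph{The sets $C_j$.} Let $D$ be the domain of a tagged disk of stage $i$. At each stage $j>i$, the preimage of the balls supporting $h_j$ is a disjoint union of subdisks of $D$. We add their boundaries to the marked graph. Consequently, each subdisk of a later stage either lies inside one of them or is disjoint from all of them.

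For $j>i$ let $D_j$ be the union of the subdisks of stages $\ge j$. This is a disjoint union of disks, and $D_{N+1}=\emptyset$. The final map of $D$ has the following properties.
\begin{enumerate}[(i)]
\item The set $D-\inter D_{i+1}$ lies over $W_i$, since no later $h_j$ moves it.
\item For $j\ge i$, the set $\partial D_{j+1}$ lies over $I_j$. Indeed, no $h_{j'}$ with $j'>j$ moves it, so $x<j+5$ there by \eqref{drift}. Each of its components also lies over some $I_{j'}$ with $j'>j$, so $x>j-4$ there.
\item For $j>i$, the set $D_j-\inter D_{j+1}$ lies over $I_j$. This follows from (ii) and from the fact that points of $D_j-D_{j+1}$ are left in the support of $h_j$.
\end{enumerate}

Let $C_j$ consist of the components of $\partial D_{j+1}$, for all tagged disks of stages $\le j$, each joined to the wall by a path over $I_j$. Then $C_N=\emptyset$. By (i), the boundary of each tagged disk of stage $j$ lies in $\nc{C_j}\le G_{W_j}$. By (iii), so does each element of $C_{j-1}$. This proves (a).
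\end{proof}

\section{Ladders and controlled homotopies}\label{ladders}

We return to the original unit of length.

\begin{defrem}
Let $\Theta$ be a tangle in $M_k$. A \emph{ladder} of \emph{step} $s$ and \emph{height} $Ns$ consists of loops $\sigma_i$ and finite sets of loops $C_i$, lying over $sI_i$ for $0\le i\le N$, with $C_N=\emptyset$. Setting $\sigma_{-1}=\omega$ and $C_{-1}=\emptyset$, we require that
$$\sigma_{i-1}=\sigma_i\quad\text{and}\quad C_{i-1}=1\qquad\text{in }G_{sW_i}/\nc{C_i}$$
for $0\le i\le N$. The \emph{top} of the ladder is $\sigma_N$.

Combining consecutive relations shows that for $-1\le p<q\le N$,
\begin{equation}\label{concat}
\sigma_p=\sigma_q\quad\text{and}\quad C_p=1\qquad\text{in }G_{((p-14)s,\,(q+5)s)}/\nc{C_q}.
\end{equation}
\end{defrem}

\begin{lemma}\label{shorten}
Suppose that $\Theta\subset M_k$ has arcs of width less than $10s$, and has a ladder of step $s$ and height $m\le1$. Let $N\ge0$, and set $K=N+1$, $s'=20Ks$ and $m'=Ns'$. Assume that $K\le k$ and $m'+5s'\le m$.

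Then some refinement $\Theta'\subset M_{k-K}$ has arcs of width less than $10s'$, and has a ladder of step $s'$ and height $m'$. Its top is homotopic to the old top over $(m'-11s',\,m+s')$. Furthermore, finitely many given homotopies over intervals $(a,b)$ with $b\ge m$ can be replaced by homotopies between the same loops over $(a-10s',b)$.
\end{lemma}

\begin{proof}
Measure $x$ in units of $s'$. Keep only those terms of the ladder whose index is a multiple of $20K$, and rename them $\sigma_i$ and $C_i$. By \eqref{concat}, for $0\le i\le N$ we have relations
\begin{equation}\label{words}
\sigma_{i-1}=\sigma_iw_i,\qquad \kappa=w_\kappa\quad(\kappa\in C_{i-1})
\end{equation}
in $G_{(i-2,i+1)}$. Here each $w$ is a product of conjugates of elements of $C_i^{\pm1}$, and the conjugating loops come from a finite set $E_i$ of loops over $(i-2,i+1)$. Let $R_i$ be the set of relators in \eqref{words}.

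Again by \eqref{concat}, there are homotopies over $(N-1,\,m/s'+1)$ which kill the elements of $C_N$ and join $\sigma_N$ to the old top.

The arcs have width less than $1/K$ in the new unit. Apply Lemma \ref{transport}, including among the given objects all the loops and homotopies just mentioned. Write $C_i'$ for the sets that it provides.

Define formal words $u_i$ in the letters $E_0\sqcup\dots\sqcup E_i\sqcup C_i$ as follows. Set $u_{-1}=1$. Let $u_i$ be $w_i$ followed by the word obtained from $u_{i-1}$ by substituting $w_\kappa$ for each $\kappa\in C_{i-1}$. By induction, $u_i$ lies in the normal closure of $C_i$ in the free group on these letters.

Let $\bar u_i$ be the loop obtained from $u_i$ by replacing each letter $g\in E_j$ by $g^{(i)}$, and set $\sigma_i'=\sigma_i\bar u_i$. This loop lies over $I_i$.

In $G_{W_i}/\nc{C_i'}$ the relations \eqref{words} hold, and so do the relations $g^{(i-1)}=g^{(i)}$. Recall that $g^{(i-1)}=g$ when $g\in E_i$. Hence $\sigma'_{i-1}=\sigma'_i$ in this group. So the $\sigma_i'$ and $C_i'$ form a ladder.

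Finally, $\bar u_N$ lies in $\nc{C_N}\le G_{I_N}$. By Lemma \ref{transport}(b), the elements of $C_N$ are null-homotopic over $(N-11,\,m/s'+1)$, and $\sigma_N$ is homotopic to the old top over the same interval. Hence so is $\sigma_N'$. The last assertion also follows from Lemma \ref{transport}(b).
\end{proof}

\begin{proposition}\label{block}
For every $\delta>0$ there exist a refinement $\Theta$ of $\alpha_0$ in $M$ whose arcs have width less than $\delta$, and a map $f:\Phi\to M$, with the following properties. The map $f$ is the identity on $\partial\Phi$, it satisfies $|x\circ f-x|<\delta$, and every arc of $\Theta$ that meets $f(\Phi)$ lies in $\{x>1/2\}$.
\end{proposition}

\begin{proof}
Choose an integer $n>\max(10,3/\delta)$ and set $d=1/n$. Define
$$s_1=\frac d{100n},\qquad N_j=\frac{jd}{s_j},\qquad K_j=N_j+1,\qquad s_{j+1}=\frac{s_j}{20K_j}.$$
The $N_j$ are integers. Set $k=K_1+\dots+K_n$. By \ref{model}, the arc $\alpha_0$ has a refinement in $M_k$ whose arcs have width less than $s_n/K_n$.

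Apply Lemma \ref{transport} with unit $s_n$, with $N=N_n$, with $E_0=\{\omega\}$, and with all other $E_i$ and all $R_i$ empty. The loops $\omega^{(i)}$ and the sets $C_i$ form a ladder of step $s_n$ and height $1$. Call its top $\tau_n$.

Now apply Lemma \ref{shorten} for $j=n-1,\dots,1$ in turn, obtaining a ladder of step $s_j$ and height $jd$, with top $\tau_j$. At each application, include among the given homotopies those already found between consecutive tops. The choice of $k$ ensures that enough of the manifolds $M_r$ are available.

The homotopy from $\tau_j$ to $\tau_{j+1}$ initially lies over $(jd-11s_j,\,(j+1)d+s_j)$. Each later application moves the left end of this interval by at most $10s_1$, and $11ns_1<d$. By \eqref{concat}, the last ladder also gives a homotopy from $\tau_0=\omega$ to $\tau_1$ on which $x<d+5s_1$.

Thus the final tangle $\Theta$ has arcs of width less than $10s_1<d$, and in its complement
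$$\tau_j\simeq\tau_{j+1}\quad\text{over }((j-1)d,\,(j+2)d)\qquad(0\le j<n).$$
The loop $\tau_n$ lies in the box $x^{-1}(1-d,1+d)$, and is null-homotopic there if we ignore $\Theta$. Such a null-homotopy meets only arcs contained in $\{x>1/2\}$.

Run the $j$-th homotopy during the time interval $[jd,(j+1)d]$, and run this null-homotopy during $[1,1+d]$. After adjusting endpoints within the wall, we obtain a continuous family of loops $\lambda_t$, for $0\le t\le2$, with $\lambda_t$ based at $(t,0,0)$. We have $\lambda_0=\omega$, the loop $\lambda_t$ is constant for $t\ge1+d$, and $|x-t|<2d$ on $\lambda_t$.

Let $a_t$ be the path from $(t,0,0)$ to $(t,1,0)$ that runs up the wall, across the top of $X$, and down the opposite face. It misses $\Theta$. For $t=0$ and for $t=2$, the path $\lambda_ta_t$ is homotopic rel endpoints to the corresponding edge of the floor. These two homotopies lie in $\omega$ and in the face $x=2$ respectively, so they also miss $\Theta$.

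Map the segment $\{x=t\}$ of $\Phi$ by $\lambda_ta_t$, and reparametrize slightly so as to insert the last two homotopies in narrow strips at the ends of $\Phi$. This defines $f$.
\end{proof}

\section{Horns and the proof of the main theorem}\label{final}

\begin{theorem}\label{main}
There is a $3$-cell $C\subset\RR^3$ whose boundary is free and is not tame.
\end{theorem}

\begin{proof}
Set $B_0=[-10,10]^3$, $p=(0,0,10)$ and $\varepsilon_k=2^{-k-2}$. Let $O$ be the open ball of radius $4$ about $p$. Fix an unknotted arc $a_0$ in the exterior of $B_0$, lying very near $p$ and having its feet on $\partial B_0$. Let $\ell$ be a small circle linking $a_0$, within distance $1$ of $p$.

We shall construct the following objects for each $k\ge0$:
\begin{itemize}
\item a PL $3$-cell $B_k$, a homeomorphism $\varphi_k:B_0\to B_k$, and a continuous map $r_k:\RR^3\to B_0$ with $r_k\varphi_k=\mathrm{id}$;
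\item a tangle $A_k\sqcup P_k$ in $\RR^3-\inter B_k$, with $P_k\cap O=\emptyset$; and
\item a compact neighborhood $N_k$ of $B_k\cup A_k$, which misses $\ell$ and lies within $\varepsilon_k$ of $B_k$.
\end{itemize}
The arcs of $P_k$ are the ones that have been cut. They serve only to show that $\ell$ is essential.

Call a set \emph{$k$-small} if both it and its image under $r_k$ have diameter less than $\varepsilon_k$. We require:
\begin{enumerate}[(1)]
\item there are disjoint disks $d_a\subset\partial B_k$, one for each arc $a$ of $A_k$, such that $d_a$ contains the feet of $a$ and no other feet, and $a\cup d_a$ is $k$-small;
\item in $\RR^3-(B_k\cup A_k\cup P_k)$, the curve $\ell$ is essential and every meridian has infinite order;
\item $N_{k+1}\subset\inter N_k$, $|\varphi_{k+1}-\varphi_k|<\varepsilon_k$, and $|r_{k+1}-r_k|<\varepsilon_k$ on $N_{k+1}$; and
\item there is a map $f_k:\partial B_k\to\RR^3-N_{k+1}$ moving each point less than $\varepsilon_k$.
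\end{enumerate}
To start, take $\varphi_0$ to be the identity, $r_0$ the nearest-point retraction, $A_0=a_0$ and $P_0=\emptyset$. Let $N_0$ be a thin neighborhood of $B_0\cup a_0$.

\smallskip
\emph{The inductive step.} Suppose that the objects of index $k$ are given. Choose disjoint paths in $\partial B_k$, avoiding $P_k$, from the disks $d_a$ to points outside $\overline O$. This is possible since $|\varphi_k-\mathrm{id}|<1$.

Take a thin regular neighborhood, in $\RR^3-\inter B_k$, of the union of $a$, $d_a$ and the corresponding path. This is a copy of $M$. We thus obtain embeddings $e_a:M\to\inter N_k$, with disjoint images missing $P_k$, such that
$$e_a^{-1}(B_k)=\Phi,\qquad e_a(\alpha_0)=a,\qquad e_a(\{x\ge1/2\})\cap O=\emptyset.$$
We map an initial portion of $M$ containing $\alpha_0$ close to $a\cup d_a$, and stretch the remainder along the path. Then $e_a(x^{-1}(t))$ is $k$-small for every $t$. By compactness, there is a $\delta>0$ such that $e_a$ takes every set of width at most $\delta$ to a $k$-small set.

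Apply Proposition \ref{block} with this $\delta$, and replace each $a$ by $e_a(\Theta)$. By Lemma \ref{inject}, condition (2) is preserved. Let $P_{k+1}$ consist of $P_k$ and the images of the arcs of $\Theta$ that lie in $\{x>1/2\}$. Let $A'$ consist of the remaining new arcs; each of them is $k$-small.

Define a map on $\partial B_k$ to be $e_afe_a^{-1}$ on each $e_a(\Phi)$ and the identity elsewhere. It moves points less than $\varepsilon_k$, and its image misses $A'\cup\inter B_k$. Pushing it slightly off $\partial B_k$ gives a map $f_k$ which still moves points less than $\varepsilon_k$, and whose image misses $B_k\cup A'$.

About the feet $q$ of $A'$ choose disjoint half-balls $b_q\subset B_k$, so small that each $\varphi_k^{-1}(b_q)$ has diameter less than $\varepsilon_{k+1}$. About the arcs of $A'$ choose disjoint tubes $T=D^2\times[0,1]$ in $\inter N_k$. These are to miss $P_{k+1}$ and $f_k(\partial B_k)$, and to have their end disks in the interiors of the disks $b_q\cap\partial B_k$. We arrange that the union $T^+$ of each tube with its two half-balls is $k$-small.

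In each tube choose a middle cylinder $D^2\times[u,v]$ of diameter less than $\varepsilon_{k+1}$, making the tube thinner if necessary. Let $B_{k+1}$ be the union of $B_k$ with all the horns $D^2\times[0,u]$ and $D^2\times[v,1]$. Let $A_{k+1}$ consist of a clasp in each middle cylinder, and take the tips of the horns as the new disks $d_a$. The effect on the complement is that of an Alexander move on each arc of $A'$, so (2) holds by Lemma \ref{inject}.

Let $\varphi_{k+1}$ be $\varphi_k$ followed by a homeomorphism $B_k\to B_{k+1}$ which stretches each $b_q$ over its horn and is the identity elsewhere. Define $r_{k+1}$ to be $\varphi_{k+1}^{-1}$ on $B_{k+1}$. Extend it over each arc $a$ of $A_{k+1}$ with values in $\varphi_{k+1}^{-1}(d_a)$, and then over $\RR^3$ by the Tietze theorem. Then (1) holds.

On $B_{k+1}\cup A_{k+1}$ the maps $r_{k+1}$ and $r_k$ agree, except at points of some $T^+$, where both take values in $r_k(T^+)$. So (3) and (4) hold if $N_{k+1}$ is a thin enough neighborhood of $B_{k+1}\cup A_{k+1}$. This completes the induction.

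\smallskip
\emph{The limit is a $3$-cell.} By (3), the $\varphi_k$ converge uniformly to a map $\varphi$ with $|\varphi-\mathrm{id}|<1$. The nested sets $N_k$ lie within $\varepsilon_k$ of $\varphi_k(B_0)$, so the set $C=\varphi(B_0)$ equals $\bigcap_kN_k$.

For $j\ge k$ and $w\in B_0$, condition (3) gives
$$|r_k\varphi_j(w)-w|=|r_k\varphi_j(w)-r_j\varphi_j(w)|<2\varepsilon_k.$$
Letting $j\to\infty$, we find that $|r_k\varphi-\mathrm{id}|\le2\varepsilon_k$ for every $k$. Hence $\varphi$ is injective. By invariance of domain, the complementary domains of the $2$-sphere $S=\varphi(\partial B_0)$ are $\varphi(\inter B_0)$ and $\RR^3-C$.

\smallskip
\emph{The sphere is free.} The maps $\varphi(w)\mapsto\varphi(tw)$, for $0<t<1$, take $S$ into $\varphi(\inter B_0)$ and converge uniformly to the inclusion as $t\to1$. By (4), the maps $f_k\varphi_k\varphi^{-1}$ take $S$ into $\RR^3-C$ and converge uniformly to the inclusion as $k\to\infty$.

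\smallskip
\emph{The sphere is wild.} First, $\ell$ is not null-homotopic in $O-C$. Indeed, a null-homotopy would miss some $N_k$ by compactness, and so would miss $B_k\cup A_k$. Since it lies in $O$, it would also miss $P_k$. This contradicts (2).

On the other hand, $\ell$ bounds a singular disk $\psi:D^2\to\RR^3$ within distance $1$ of $p$. Let $E\subset S$ be the image under $\varphi$ of the closed disk of radius $2$ about $p$ in $\partial B_0$. Since $|\varphi-\mathrm{id}|<1$, we have $\psi(D^2)\cap S\subset E\subset O$. By the Tietze theorem, the restriction of $\psi$ to $\psi^{-1}(S)$ extends to a map $\psi^{-1}(C)\to E$. Replacing $\psi$ by this map on $\psi^{-1}(C)$, we obtain a null-homotopy of $\ell$ in $O-\inter C$.

If $S$ were tame, it would have a collar in $\RR^3-\inter C$. A short push along the collar would then give a null-homotopy of $\ell$ in $O-C$, which we have shown to be impossible.
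\end{proof}

\end{document}
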